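\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\H{\mathcal H}
\def\th{\theta}
\def\vt{\vartheta}
\def\si{\sigma}
\def\om{\omega}
\def\ka{\kappa}
\def\la{\lambda}
\def\ep{\epsilon}
\def\d{{\rm d}}
\def\sm{\setminus}
\begin{document}
\title{Proving the unoriented angle criterion for angles up to $\pi/6$\\
by evolving quadric cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A pair of $m$-planes through the origin is the simplest singular minimal cone.
Whether it minimizes area decides whether two sheets of a solution of Plateau's
problem may cross in that position. For {\it oriented} surfaces the answer is the
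angle criterion of Nance \cite{Nanc} and Lawlor \cite{Law1}. This paper concerns
the same question for {\it unoriented} surfaces, that is, chains mod 2, which goes
back to work of Morgan \cite{Mor1,Mor2} in the early 1980s.

Let $0\le\th_1\le\cdots\le\th_m\le\pi/2$ be the angles between the planes. The
oriented criterion shows that $\th_1+\cdots+\th_m\ge\pi$ is necessary for
minimizing mod 2, and the natural conjecture is that it is sufficient. The
difficulty is that Nance's proof uses calibrations, and a calibration cannot be
integrated over a nonorientable competitor.

Morgan settled the case $m=2$, and his projection argument works whenever two of
the angles are $\pi/2$. Lawlor's curvature criterion \cite{Law2} applies when the
{\it smallest} angle exceeds a constant depending on $m$. Liu \cite{Liu} has
recently introduced another method for proving that cones minimize mod 2. As far as
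I know, the only pairs with angle sum exactly $\pi$ previously known to minimize
mod 2 are those with angles $(0,\ldots,0,\pi/2,\pi/2)$. Minimality of unions of
planes in Almgren's sense is a different problem, with a different threshold; see
\cite{Law3,Lian}.

Our main result, Theorem \ref{main}, is that the pair minimizes area mod 2 whenever
\[
\sum_{j=1}^m\min(\th_j,\pi/6)\ge\pi .
\]
This proves the conjecture, with its sharp constant, for all pairs with
$\th_m\le\pi/6$, and for all pairs with equal angles when $m\ge6$. It also shows
that an angle sum of $3\pi$ suffices in every dimension. We do not prove the whole
conjecture, and the cases left open are described in \S\ref{s6}.

The method comes from Joyce \cite{Joyc}, who builds special Lagrangian $m$-folds by
moving a quadric through a family of linear maps, so that a p.d.e.\ becomes an
o.d.e. We apply this idea to the map that proves minimality. We fill a
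neighbourhood of one plane with a family of nested quadric cones, and retract it
onto the plane by a map that is linear on each cone. The condition that this map
should not increase area then follows from $m$ uncoupled Riccati inequalities, which
we solve explicitly. The use of a retraction that sends everything outside a cone
to the origin is due to Lawlor \cite{Law2}, whose cones are round. Ours turn and
change shape with the ellipsoids of a Lawlor neck, and this makes the result sharp.

Background is collected in \S\ref{s2}. The general construction is in \S\ref{s3},
and the main theorem is deduced from it in \S\ref{s4}. In \S\ref{s5} we show that
Lawlor necks with angles at most $\pi/6$ minimize area mod 2, and that they are the
only connected minimal submanifolds with their asymptotic planes, whether
orientable or not. Uniqueness theorems of this kind for oriented cycles are due to
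Lee \cite{Lee} and Li and Wang \cite{LiWa}.

\section{Area-minimizing pairs of planes}
\label{s2}

We first recall chains mod 2, following Federer \cite[4.2.26]{Fede}.

\begin{dfn} By an {\it $m$-chain} we mean a compactly supported rectifiable
$m$-dimensional flat chain mod 2 in a Euclidean space. We identify it with its
underlying rectifiable set $T$, so that its mass is $\H^m(T)$. A closed set $L$
which is a finite union of $m$-submanifolds {\it minimizes area mod} 2 if
$\H^m(T)\ge\H^m(S)$ whenever $S$ is the intersection of $L$ with a ball and $T$ is
an $m$-chain with $\partial T=\partial S$.
\end{dfn}

We use two standard facts. A locally Lipschitz map $G$ pushes chains forward,
commuting with $\partial$, and the mass of $G_\#T$ is at most the integral over $T$
of the Jacobian of $G|_T$. Also, an $m$-chain in $\R^m$ with zero boundary is zero.

Orthogonal projections do not increase mass, so minimality does not depend on the
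ambient dimension. Thus any pair of distinct $m$-planes through 0 may be taken to be
\begin{equation}
P_1=\R^m,\qquad
P_2=\bigl\{(e^{i\th_1}x_1,\ldots,e^{i\th_m}x_m):x\in\R^m\bigr\}
\quad\text{in }\C^m,
\label{planes}
\end{equation}
with $0\le\th_1\le\cdots\le\th_m\le\pi/2$. The reflection
$\iota(z)=(e^{i\th_1}\bar z_1,\ldots,e^{i\th_m}\bar z_m)$ exchanges $P_1$ and $P_2$.

The theorem of Nance and Lawlor \cite{Nanc,Law1} says that for one choice of
relative orientation the integral current $P_1+P_2$ minimizes area if and only if
$\th_m\le\th_1+\cdots+\th_{m-1}$, and for the other if and only if
$\pi-\th_m\le\th_1+\cdots+\th_{m-1}$. Reducing a competitor mod 2 does not increase
its mass. This gives:

\begin{prop} If\/ $P_1\cup P_2$ minimizes area mod\/ $2$ then
$\th_1+\cdots+\th_m\ge\pi$.
\label{nec}
\end{prop}

\begin{conj} The converse of Proposition \ref{nec} holds.
\label{conj}
\end{conj}

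In place of calibrations we shall use the following maps. For a map $F$ into $\R^m$
write $JF=\det(DF\,DF^T)^{1/2}$. The Jacobian of $DF$ on any $m$-plane is at most
$JF$. When $JF>0$, equality holds only for the plane $(\ker DF)^\perp$.

\begin{dfn} A {\it partial retraction} $(U,F)$ consists of an open cone
$U\subset\C^m\sm\{0\}$ containing $\R^m\sm\{0\}$, and a continuous map
$F:\C^m\to\R^m$, such that
\begin{itemize}
\item[(i)] $F$ is the identity on $\R^m$, and $F=0$ outside $U$;
\item[(ii)] $F$ is locally Lipschitz on $U$, and smooth on $U\sm\R^m$;
\item[(iii)] $JF\le1$ on $U\sm\R^m$.
\end{itemize}
\end{dfn}

The extra factor $\C^l$ in the next result will take care of zero angles.

\begin{prop} Let\/ $(U,F)$ be a partial retraction and\/ $l\ge0$. Put\/ $n=m+l$,
$\hat U=U\times\C^l$ and\/ $\hat F=F\times\mathrm{Re}:\C^m\times\C^l\to\R^n$.
Suppose $S$ is an $n$-chain such that\/ $\hat F$ is injective and preserves $\H^n$
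on $S\cap\hat U$. Then every $n$-chain $T$ with\/ $\partial T=\partial S$ satisfies
$\H^n(T\cap\hat U)\ge\H^n(S\cap\hat U)$.
\label{compare}
\end{prop}

\begin{proof} For $\ep>0$ define a 1-Lipschitz map of $\R^m$ by
$\rho_\ep(x)=\max(0,1-\ep/|x|)\,x$, and let $G=(\rho_\ep\circ F)\times\mathrm{Re}$.
As $\rho_\ep\circ F$ vanishes near every zero of $F$, the map $G$ is locally
Lipschitz everywhere. The chains $G_\#T$ and $G_\#S$ in $\R^n$ have the same
boundary, so they are equal.

The set where $|F|\le\ep$ contains the complement of $\hat U$, and $G$ maps it into
the null set $\{0\}\times\R^l$. On the rest of $T$ the Jacobian of $G|_T$ is at most
1 almost everywhere. This follows from (iii) away from $\R^m\times\C^l$, and on
$\R^m\times\C^l$ the map $G$ is 1-Lipschitz. So $G_\#T$ has mass at most
$\H^n(T\cap\hat U)$.

On the other hand $G$ is injective on the part of $S$ where $|F|>\ep$. So the mass
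of $G_\#S$ is the measure of $(\rho_\ep\times\mathrm{id})(\hat F(S\cap\hat U))$,
which tends to $\H^n(S\cap\hat U)$ as $\ep\to0$.
\end{proof}

\section{Retractions from evolving quadrics}
\label{s3}

In \S\ref{s31} we write Lawlor's necks in a convenient parameter. In \S\ref{s32} we
attach a quadric cone to each of their ellipsoids and define the retraction, and in
\S\ref{s33} we estimate its Jacobian. Throughout, $m\ge2$.

\subsection{The evolving ellipsoids}
\label{s31}

Fix $a_1,\ldots,a_m>0$. For $t\in(0,\pi)$ define $u(t)\ge0$ by
$\prod_j(1+a_ju)=\sin^{-2}t$, and put
\[
s=\cot t,\qquad \ka_j=\frac{a_j}{1+a_ju},\qquad K=\sum_j\ka_j,\qquad
\om_j=\frac{\ka_j}{K},\qquad \phi_j(t)=\int_0^t\om_j .
\]
Then $\sum_j\om_j=1$ and $\sum_j\phi_j=t$. As $t\to0$ we have $u\to\infty$, so
$\om_j\to1/m$. Differentiating the definition of $u$ gives $Ku'=-2s$, and hence
\begin{equation}
\ka_j'=2s\,\om_j\ka_j .
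\label{kappa}
\end{equation}
So the functions $w_j=\ka_j^{-1/2}e^{i\phi_j}$ satisfy $w_j'=\om_j(i-s)w_j$. After a
change of time variable this is Joyce's system
$w_j'=\overline{\prod_{k\ne j}w_k}$. By \cite[Th.~5.1]{Joyc}, for each $c>0$ the set
\[
N_c=\bigl\{(w_1(t)x_1,\ldots,w_m(t)x_m):t\in(0,\pi),\ x\in\R^m,\ |x|^2=c\bigr\}
\]
is special Lagrangian. These are the {\it Lawlor necks} \cite{Law1,Harv}. Write
$N_c^+$ for the half with $t<\pi/2$.

The neck $N_c$ is asymptotic to the planes \eqref{planes} with angles
$\vt_j=\phi_j(\pi)=2\phi_j(\pi/2)$, which sum to $\pi$. Since
$w_j(\pi-t)=e^{i\vt_j}\overline{w_j(t)}$, the reflection exchanging these planes
also exchanges the halves of $N_c$. Part (a) of the next lemma is due to Lawlor.

\begin{lem} {\rm(a)} Any $\vt_1,\ldots,\vt_m>0$ with sum $\pi$ arise from some
$a_1,\ldots,a_m>0$.

{\rm(b)} If all\/ $\vt_j\le\pi/6$, then $\phi_j(t)\le t/6$ for all\/ $j$ and all\/
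$t\in(0,\pi/2]$.
\label{angles}
\end{lem}

\begin{proof} The formulae above make sense on the closed simplex $a_j\ge0$,
$\sum a_j=1$. By dominated convergence $a\mapsto\vt/\pi$ is a continuous map of this
simplex to itself, and $\vt_j=0$ exactly when $a_j=0$. It preserves every face, so
it has degree one, and (a) follows.

For (b), let $a_k$ be the largest of the $a_j$. Each ratio
$\ka_j/\ka_k=(a_k^{-1}+u)/(a_j^{-1}+u)$ is at most 1 and is nondecreasing in $u$,
while $u$ decreases on $(0,\pi/2]$. So $\om_k\ge\om_j$, and $\om_k$ is nondecreasing
there. Thus $\phi_k$ is convex, and
$\phi_j(t)\le\phi_k(t)\le t\vt_k/\pi\le t/6$.
\end{proof}

\subsection{The evolving cones}
\label{s32}

For $z\in\C^m$ and $t\in[0,\pi/2]$ define real coordinates $X,Y$, which rotate with
the ellipsoids, by $X_j+iY_j=e^{-i\phi_j(t)}z_j$. At fixed $z$ we have
\begin{equation}
\partial_tX_j=\om_jY_j,\qquad \partial_tY_j=-\om_jX_j .
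\label{rot}
\end{equation}

\begin{dfn} A set of {\it cone data} consists of smooth functions
$\si_1,\ldots,\si_m:(0,\pi/2]\to[0,\infty)$ with $\si_j\tan\phi_j\le\frac12$ and
\begin{equation}
-\si_j'>\om_j\bigl(2\si_j^2+2\si_js+2s^2+\tfrac32\bigr).
\label{ric}
\end{equation}
Given cone data, define quadratic forms $q_t$ on $\C^m$, a cone $U$ and functions
$\la_j$ by
\[
q_t(z)=\sum_j\ka_jY_j(X_j+\si_jY_j),\qquad U=\{q_{\pi/2}<0\},\qquad
\la_j(t)=\exp\Bigl(-\int_0^t\om_j(t')\tan t'\,\d t'\Bigr).
\]
\label{data}
\end{dfn}

Observe that $\prod_j\la_j=\cos t$, and that each $\la_j$ decreases from 1 to 0 on
$[0,\pi/2)$.

\begin{thm} Suppose we are given cone data. Then each $z\in U\sm\R^m$ satisfies
$q_t(z)=0$ for a unique $t=t(z)\in(0,\pi/2)$. Put\/ $t(z)=0$ on $\R^m\sm\{0\}$, and
define
\[
F(z)=(\la_1X_1,\ldots,\la_mX_m)\big|_{t=t(z)}\quad\text{for }z\in U,\qquad
F(z)=0\quad\text{for }z\notin U .
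\]
Then $(U,F)$ is a partial retraction. Moreover:
\begin{itemize}
\item[{\rm(a)}] at\/ $z\in U\sm\R^m$, the Jacobian of\/ $DF$ on an $m$-plane equals
$1$ if and only if\/ $z$ lies on some $N_c^+$ and the plane is $T_zN_c^+$;
\item[{\rm(b)}] $F$ maps each $N_c^+$ bijectively onto $\R^m\sm\{0\}$;
\item[{\rm(c)}] there is $C>0$ such that\/ $|F(x+iy)-x|\le C|y|^2/|x|$ when
$|y|<|x|/C$.
\end{itemize}
\label{retr}
\end{thm}

The cone $q_t=0$ contains the plane $Y=0$, which holds the ellipsoid of $N_c$ at
time $t$. The weights $\ka_j$ and the factors $\la_j$ are chosen to make $F$
preserve area on the necks. The $\si_j$ control how the cones close up around
$\R^m$, and \eqref{ric} says that they must open out fast enough as $t$ increases.

\subsection{Proof of Theorem \ref{retr}}
\label{s33}

We divide the proof into four steps. Define vectors $p,r,A,B\in\R^m$ and numbers
$Z_j$ by
\[
p_j=\om_jX_j,\quad r_j=\om_jY_j,\quad A_j=p_j-sr_j,\quad
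B_j=p_j+2\si_jr_j,\quad Z_j=-\si_j'/\om_j .
\]
Thus $B_j=A_j+(2\si_j+s)r_j$.

\medskip\noindent{\bf Step 1: the cones are nested.}
Let $D=-K^{-1}\partial_tq_t(z)$. From \eqref{kappa} and \eqref{rot} we find
\begin{align}
D&=\sum_j\bigl[p_j^2+2(\si_j-s)p_jr_j+(Z_j-1-2s\si_j)r_j^2\bigr]\notag\\
&=\sum_j\bigl[A_j^2+2\si_jA_jr_j+(Z_j-1-s^2)r_j^2\bigr].
\label{D}
\end{align}
So \eqref{ric} gives
\begin{equation}
D\ge\sum_j\bigl[(A_j+\si_jr_j)^2+(\si_j^2+s^2+\tfrac12)r_j^2\bigr].
\label{Dpos}
\end{equation}
Hence $q_t(z)$ is strictly decreasing in $t$, with nonzero derivative, for each
$z\ne0$.

For real $z=x\ne0$ we have
\begin{equation}
q_t(x)=-\sum_j\ka_jx_j^2\sin\phi_j\cos\phi_j\,(1-\si_j\tan\phi_j)<0,
\label{real}
\end{equation}
so $\R^m\sm\{0\}\subset U$. Now let $z=x+iy$ with $y\ne0$, and let $t\to0$. Then
$\si_j\to\infty$ by \eqref{ric}, because $s^2$ is not integrable at 0. Each term
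$Y_j(X_j+\si_jY_j)$ is at least $-X_j^2/4\si_j$, and those with $y_j\ne0$ tend to
$+\infty$. As $\om_j\to1/m$, it follows that $q_t(z)>0$ for small $t$.

Therefore $t(z)$ exists and is unique on $U\sm\R^m$, and it is smooth there by the
implicit function theorem. It tends to 0 at points of $\R^m\sm\{0\}$, by
\eqref{real}, and to $\pi/2$ at points of $\partial U\sm\{0\}$. Since also
$|F(z)|\le|z|$, the map $F$ is continuous on $\C^m$. It is the identity on $\R^m$.

\medskip\noindent{\bf Step 2: the Jacobian.}
Work at a point of $U\sm\R^m$. Let $\d X_j,\d Y_j$ be the differentials taken with
$t$ held fixed, which form an orthonormal coframe. Differentiating $q_{t(z)}(z)=0$
and the formula for $F$ gives
\begin{equation}
\d t=\frac{r\cdot\d X+B\cdot\d Y}{D},\qquad
\d F_j=\la_j\Bigl(\d X_j-\frac{A_j}{s}\,\d t\Bigr).
\label{dF}
\end{equation}
By \eqref{Dpos}, each of $|A|,|B|,|r|$ is at most an absolute constant times
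$\sqrt D$. So $DF$ is bounded where $t\le\pi/4$. As $F$ is continuous and $\R^m$ has
codimension at least 2, we see that $F$ is locally Lipschitz on $U$.

Apart from the factors $\la_j$, the matrix of $DF$ is $(I+v\alpha^T\,|\,v\beta^T)$,
where $v=-A/s$, $\alpha=r/D$ and $\beta=B/D$. Its maximal minors are
$1+\alpha\cdot v$, the numbers $\pm v_j\beta_k$, and zeros. The Cauchy--Binet
formula gives
\[
(JF)^2=\cos^2t\,\bigl[(1+\alpha\cdot v)^2+|v|^2|\beta|^2\bigr]
=\frac{\sin^2t}{D^2}\bigl[(sD-r\cdot A)^2+|A|^2|B|^2\bigr].
\]
Using $\sin^{-2}t=1+s^2$, we rewrite this as
\begin{equation}
1-(JF)^2=\frac{\sin^2t}{D^2}
\Bigl[(D+s\,r\cdot A)^2-(1+s^2)(r\cdot A)^2-|A|^2|B|^2\Bigr].
\label{jac}
\end{equation}

From \eqref{D} and the formula for $B_j$ in terms of $A_j$ we have
\[
D+s\,r\cdot A=\tfrac12\bigl(|A|^2+|B|^2\bigr)
+\sum_j\bigl[Z_j-1-s^2-\tfrac12(2\si_j+s)^2\bigr]r_j^2 .
\]
Inequality \eqref{ric} says precisely that each square bracket exceeds
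$\frac12(1+s^2)$. Therefore
\begin{align*}
D+s\,r\cdot A&\ge\tfrac12\bigl(|A|^2+|B|^2+(1+s^2)|r|^2\bigr)\\
&\ge|A|\bigl(|B|^2+(1+s^2)|r|^2\bigr)^{1/2}
\ge\bigl(|A|^2|B|^2+(1+s^2)(r\cdot A)^2\bigr)^{1/2},
\end{align*}
and the first inequality is strict unless $r=0$. By \eqref{jac} we get $JF\le1$,
with strict inequality unless $Y=0$. So $(U,F)$ is a partial retraction.

\medskip\noindent{\bf Step 3: the necks.}
The points of $U\sm\R^m$ with $Y=0$ are the points $(w_j(t)x_j)$ with
$t\in(0,\pi/2)$ and $x\ne0$. They form an $(m+1)$-manifold foliated by the $N_c^+$.
At such a point $r=0$, $A=B=p$ and $D=|p|^2$.

In the coordinates $(X,Y)$, the plane $T_zN_c^+$ is spanned by the vectors $(e,0)$
with $e\perp p$, and the vector $(-sp,p)$, which has length $|p|/\sin t$. By
\eqref{dF}, and omitting the factors $\la_j$, these are mapped to $e$ and to
$-(s+s^{-1})p=-p/(\sin t\cos t)$. As $\prod\la_j=\cos t$, the Jacobian on $T_zN_c^+$
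is 1. Only one plane can attain $JF$, so this proves (a).

On $N_c^+$ we have $F=(\mu_j(t)x_j)$ with $\mu_j=\la_j\ka_j^{-1/2}$. Each $\mu_j$
decreases strictly from $\infty$ to 0 on $(0,\pi/2)$. So each
$\xi\in\R^m\sm\{0\}$ satisfies $\sum\xi_j^2/\mu_j^2=c$ for exactly one $t$, and (b)
follows.

\medskip\noindent{\bf Step 4: behaviour near $\R^m$.}
For small $t$ we have $\phi_j\sim t/m$, and so $\si_j=O(1/t)$. Let $|x|=1$. By
\eqref{real} there is $c_0>0$ with $q_t(x)\le-c_0Kt$ for small $t$. If
$|y|\le\ep t$ with $\ep\le1$, then $q_t(x+iy)-q_t(x)=O(\ep Kt)$. Fixing $\ep$ small,
we get $q_t(x+iy)<0$. By homogeneity, $t(x+iy)\le|y|/(\ep|x|)$ whenever $|y|/|x|$ is
small. Finally,
\[
F_j-x_j=(\la_j\cos\phi_j-1)x_j+\la_j\sin\phi_j\,y_j=O\bigl(t^2|x|+t|y|\bigr),
\]
which gives (c). \hfill$\Box$

\section{The angle criterion mod 2}
\label{s4}

Two things remain to be done. We must find cone data, and we must check that the
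resulting cones around $P_1$ and $P_2$ do not overlap.

\subsection{An explicit solution of the Riccati inequalities}

The coefficients $\om_j$ in \eqref{ric} are not elementary functions. We remove them
by using $\phi_j$ as the variable in the $j$th inequality. For $0<\phi\le\pi/12$
define
\[
\si(\phi)=\tfrac12\cot3\phi+\tfrac1{10}\tan3\phi .
\]

\begin{lem} For $0<\phi\le\pi/12$ we have
\begin{itemize}
\item[{\rm(a)}] $-\d\si/\d\phi>2\si^2+2\si s+2s^2+\frac32$ whenever
$0\le s\le\cot6\phi$;
\item[{\rm(b)}] $\si\tan\phi\le\frac12$;
\item[{\rm(c)}] $\si\ge\tan(\pi/4-\phi)$.
\end{itemize}
\label{sigma}
\end{lem}

\begin{proof} Put $\tau=\tan3\phi\in(0,1]$. In (a) it is enough to take
$s=\cot6\phi=(1-\tau^2)/2\tau$. The two sides are then
\[
\frac3{2\tau^2}+\frac65-\frac3{10}\tau^2\qquad\text{and}\qquad
\frac3{2\tau^2}+\frac3{10}+\frac{21}{50}\tau^2,
\]
and their difference is $\frac9{10}-\frac{18}{25}\tau^2>0$. As $\tan\phi\le\tau/3$,
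we have $\si\tan\phi\le\frac16+\frac1{30}$, giving (b). By (a),
$-\d\si/\d\phi>1+\si^2$, so $\phi+\arctan\si$ is decreasing. Its value at $\pi/12$
is $\pi/12+\arctan\frac35$, which exceeds $\pi/4$ because $\frac35>1/\sqrt3$. This
proves (c).
\end{proof}

Suppose all $\vt_j\le\pi/6$. Lemma \ref{angles}(b) gives $6\phi_j(t)\le t$, so that
$0\le\cot t\le\cot6\phi_j(t)$ on $(0,\pi/2]$. Since $\phi_j'=\om_j$, parts (a) and
(b) above show:

\begin{cor} If all\/ $\vt_j\le\pi/6$, then $\si_j(t)=\si(\phi_j(t))$ is a set of
cone data.
\label{exist}
\end{cor}

\subsection{Separating the two planes}

\begin{prop} Let\/ $P_1,P_2$ and\/ $\iota$ be as in {\rm\S\ref{s2}}, and suppose
$0<\vt_j\le\min(\th_j,\pi/6)$ and\/ $\sum\vt_j=\pi$. Let\/ $(U,F)$ be the partial
retraction given by Lemma \ref{angles}{\rm(a)}, Corollary \ref{exist} and Theorem
\ref{retr}. Then $U\cap\iota(U)=\emptyset$.
\label{disj}
\end{prop}

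\begin{proof} It is enough to show that $q_{\pi/2}(z)+q_{\pi/2}(\iota z)\ge0$, and
we do this one coordinate at a time. At $t=\pi/2$ we have $\phi_j=\vt_j/2$. Put
$\delta=\th_j/2-\phi_j$, so that $0\le\delta\le\pi/4-\phi_j$. Then
$\si_j\ge\tan\delta$ by Lemma \ref{sigma}(c).

Write $z_j=\rho\,e^{i(\th_j/2+\psi)}$. Then $X_j+iY_j=\rho\,e^{i(\delta+\psi)}$, and
$\iota$ changes the sign of $\psi$. The $j$th term of the sum is therefore
\[
\ka_j\rho^2\bigl[\sin2\delta\cos2\psi+\si_j(1-\cos2\delta\cos2\psi)\bigr].
\]
The bracket is affine in $\cos2\psi$. Its values at $\cos2\psi=1$ and $-1$ are
$2\sin\delta\,(\cos\delta+\si_j\sin\delta)$ and
$2\cos\delta\,(\si_j\cos\delta-\sin\delta)$, and both are nonnegative.
\end{proof}

We can now prove our main theorem.

\begin{thm} Let\/ $P_1,P_2$ be $m$-planes through the origin in a Euclidean space,
with angles $\th_1,\ldots,\th_m\in[0,\pi/2]$. If
\begin{equation}
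\sum_{j=1}^m\min(\th_j,\pi/6)\ge\pi,
\label{crit}
\end{equation}
then $P_1\cup P_2$ minimizes area mod\/ $2$.
\label{main}
\end{thm}

\begin{proof} Suppose $l$ of the angles are zero and $k=m-l$ are not. Then
$P_i=P_i'\times\R^l$ in $\C^k\times\C^l$, where $P_1',P_2'$ have the nonzero angles.
By \eqref{crit} we can choose $\vt_j$ for $P_1',P_2'$ as in Proposition \ref{disj}.
We obtain a partial retraction $(U,F)$ in $\C^k$, and disjoint sets
$\hat U=U\times\C^l$ and $\hat U'=\iota(U)\times\C^l$. Up to null sets, they contain
$P_1$ and $P_2$ respectively.

Let $S$ be the intersection of $P_1\cup P_2$ with a ball, and let
$\partial T=\partial S$. The set $S\cap\hat U$ lies in $P_1$, where $\hat F$ is the
identity. So $\H^m(T\cap\hat U)\ge\H^m(S\cap\hat U)$ by Proposition \ref{compare}.
Reflecting by $\iota$ gives the same inequality for $\hat U'$. Adding the two gives
$\H^m(T)\ge\H^m(S)$.
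\end{proof}

Combining this with Proposition \ref{nec}, we obtain:

\begin{cor} Let\/ $P_1,P_2$ be distinct\/ $m$-planes through the origin.
\begin{itemize}
\item[{\rm(a)}] If all\/ $\th_j\le\pi/6$, then $P_1\cup P_2$ minimizes area mod\/
$2$ if and only if\/ $\th_1+\cdots+\th_m\ge\pi$.
\item[{\rm(b)}] If\/ $m\ge6$ and all the angles equal\/ $\th$, then $P_1\cup P_2$
minimizes area mod\/ $2$ if and only if\/ $\th\ge\pi/m$.
\item[{\rm(c)}] If\/ $\th_1+\cdots+\th_m\ge3\pi$, then $P_1\cup P_2$ minimizes area
mod\/ $2$.
\end{itemize}
\end{cor}

For (c), note that $\min(\th_j,\pi/6)\ge\th_j/3$.

\section{Lawlor necks among unoriented submanifolds}
\label{s5}

Being special Lagrangian, a Lawlor neck minimizes area among oriented competitors.
Our retractions preserve area on it, so we can say more.

\begin{thm} A Lawlor neck whose angles $\vt_j$ are all at most\/ $\pi/6$ minimizes
area mod\/ $2$.
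\end{thm}

\begin{proof} Take $\th_j=\vt_j$ in Proposition \ref{disj}, using the $a_j$ of the
given neck $N_c$. Then $N_c\cap U=N_c^+$ and $N_c\cap\iota(U)=\iota(N_c^+)$, and
these cover $N_c$ up to a null set. By Theorem \ref{retr}(a),(b), the map $F$ is
injective and preserves $\H^m$ on $N_c^+$. Apply Proposition \ref{compare} in $U$
and in $\iota(U)$, and add the results.
\end{proof}

Next we turn to uniqueness. We call a properly immersed $m$-fold $L$ in $\C^m$,
without boundary, {\it asymptotic to} $P_1\cup P_2$ if outside a compact subset it
consists of two graphs, of functions $f_i$ from the complement of a ball in $P_i$
to $P_i^\perp$, with
\[
|f_i(x)|+|x|\,|Df_i(x)|=O(|x|^{2-m}).
\]
This is the usual decay rate for a planar end of a minimal submanifold. We do not
assume that $L$ is orientable, Lagrangian or stable.

\begin{thm} Suppose all\/ $\th_j>0$ and\/ \eqref{crit} holds. Let\/ $L$ be a minimal
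$m$-fold in $\C^m$ asymptotic to $P_1\cup P_2$. Then either $L=P_1\cup P_2$, or
$\th_1+\cdots+\th_m=\pi$ and\/ $L$ is a Lawlor neck.
\end{thm}

\begin{proof} Choose $\vt_j$ and $(U,F)$ as in Proposition \ref{disj}. Note that
$m\ge6$. Let $L_R$ be the compact part of $L$ left after removing the two graphs
over $|x|>R$. Let $\Gamma_1,\Gamma_2$ be its boundary components, and $b_m$ the
volume of the unit ball in $\R^m$.

On $\Gamma_i$ the quantities $|f_i|/R$ and $|Df_i|$ are $O(R^{1-m})$. They enter the
volume element of $\Gamma_i$, and the product of $z$ with the outward conormal
$\nu$, only quadratically. As $L$ is minimal,
\begin{equation}
\mathrm{vol}(L_R)=\frac1m\int_{\partial L_R}z\cdot\nu=2b_mR^m+O(R^{2-m}).
\label{vol}
\end{equation}

For large $R$ we have $\Gamma_2\subset\iota(U)$, so $F=0$ on $\Gamma_2$. On
$\Gamma_1$, Theorem \ref{retr}(c) gives $|F-x|\le C'R^{3-2m}$. So $F|_{\partial L_R}$
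has odd degree about every $\xi\in\R^m$ with $0<|\xi|<R-C'R^{3-2m}$, and all such
$\xi$ lie in $F(L_R\cap U)$.

Define $J$ on $L$ to be the Jacobian of $F|_L$ in $U$, that of $(F\circ\iota)|_L$ in
$\iota(U)$, and zero elsewhere. Then $J\le1$ almost everywhere. The area formula,
applied to both maps, gives $\int_{L_R}J\ge2b_mR^m-O(R^{2-m})$. Comparing with
\eqref{vol} and letting $R\to\infty$, we find that $J=1$ almost everywhere on $L$.
In particular, almost all of $L$ lies in $U\cup\iota(U)$.

If $L\cap U\subset P_1$ and $L\cap\iota(U)\subset P_2$, it follows that
$L=P_1\cup P_2$. Otherwise, after reflecting, we may suppose that $L$ meets
$U\sm\R^m$. There $J\equiv1$ by continuity. By Theorem \ref{retr}(a), this part of
$L$ lies in the manifold foliated by the $N_c^+$, and is tangent to the leaves. So
$L$ shares an open set with some $N_c$.

Minimal submanifolds are real analytic and $L$ is proper, so $L$ contains all of
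$N_c$. The two ends of $N_c$ must then be the two ends of $L$, which forces
$\vt_j=\th_j$ for all $j$. Any further component of $L$ would be compact and
minimal, which is impossible. Hence $L=N_c$.
\end{proof}

\section{Discussion}
\label{s6}

Conjecture \ref{conj} remains open in general for pairs with $\sum\th_j\ge\pi$ that
fail \eqref{crit}. In particular, Theorem \ref{main} says nothing when $m\le5$.

The number 6 is a real limit of our construction. Near $t=0$ we have
$\om_j\approx1/m$ and $s\approx1/t$, and $\si_j=k/t$ satisfies the leading part of
\eqref{ric} only if $2k^2+(2-m)k+2\le0$. This has a solution $k\ge0$ exactly when
$m\ge6$.

Morgan's proof for $m=2$ uses two projections whose supports overlap, and bounds the
sum of their Jacobians. This suggests trying several evolving linear maps at once in
low dimensions. The first case to decide is the following.

\medskip
{\bf Problem.} Does $\R^3\cup e^{i\pi/3}\R^3$ minimize area mod 2 in $\C^3$?

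\end{document}
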